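# Dehn surgery on knots and the volume of hyperbolic 3-manifolds with large systole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a universal constant $R$ with the following property. If $Y$ is a closed hyperbolic 3-manifold with systole at least $R$, then every Dehn surgery on every knot in $Y$ has simplicial volume at least $\operatorname{vol}(Y)/4200$. Consequently, a hyperbolic manifold obtained by surgery on a knot in a closed 3-manifold $\Sigma$ has systole at most $R+\log(1+\|\Sigma\|)$. In particular, one bound serves for all surgeries on all knots in all Seifert fibered spaces.

*2020 Mathematics Subject Classification.* Primary 57K32; Secondary 57K10, 20F65.

## 1. Introduction

Boden and Curtis [BC] compute the $SL_2(\mathbb C)$ Casson invariant of Seifert fibered homology spheres, and then reach hyperbolic manifolds by means of the surgery formula of [C]. This is a standard way to study a 3-manifold invariant, and it raises a basic question: which hyperbolic manifolds are one Dehn surgery away from a Seifert fibered space, or from any given manifold? The purpose of this paper is to give a geometric obstruction that is independent of the knot and of the slope.

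We first fix notation. All 3-manifolds are connected and oriented. For a closed hyperbolic manifold $Y=\mathbb H^3/\Gamma$, let $\ell(g)$ be the translation length of $g\in\Gamma$. The *systole* $\operatorname{sys}(Y)$ is the minimum of $\ell(g)$ over $g\ne1$. The *simplicial volume* $\|\Sigma\|$ of a closed manifold is the infimum of the $\ell^1$-norms of its real fundamental cycles. It is proportional to the volume when $\Sigma$ is hyperbolic. It vanishes for Seifert fibered spaces, graph manifolds, and their connected sums [G, So].

**Theorem 1.1.** *There is a constant $R$ such that the following holds. Let $Y$ be a closed hyperbolic 3-manifold with $\operatorname{sys}(Y)\ge R$. If $\Sigma$ is obtained by Dehn surgery on a knot in $Y$, then*
$$\operatorname{vol}(Y)\le 4200\,\|\Sigma\|.$$

Some hypothesis on $Y$ is needed, since surgeries on knots in $S^3$ have arbitrarily large volume. Applying the theorem to the dual knot gives a statement with no such hypothesis.

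**Corollary 1.2.** *Let $\Sigma$ be any closed 3-manifold, and let $Y$ be a hyperbolic manifold obtained by Dehn surgery on a knot in $\Sigma$. Then*
$$\operatorname{sys}(Y)\le R+\log(1+\|\Sigma\|).$$
*In particular, $\operatorname{sys}(Y)\le R$ if $\Sigma$ is a Seifert fibered space or a graph manifold.*

The closest earlier results concern complements. Adams and Reid [AR] bound the systole of hyperbolic link complements in non-hyperbolic manifolds by a universal constant. Lakeland and Leininger [LL] treat hyperbolic ambient manifolds, with a bound logarithmic in the volume. Corollary 1.2 is the counterpart of these results for closed surgeries on knots.

Estimates for the change of volume under filling, such as [FKP], require the slope to be longer than $2\pi$. Theorem 1.1 covers short slopes and non-hyperbolic knots as well. For recent obstructions to surgery descriptions of a different nature, see Chen and Lodha [CL] and Daemi, Liu and Miller Eismeier [DLM].

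Theorem 1.1 is deduced from a statement about groups.

**Theorem 1.3.** *Suppose $\operatorname{sys}(Y)\ge R$. For every $w\in\Gamma$ there is a quotient $Q$ of $\Gamma$ in which $w$ is trivial, such that the volume class in $H^3(\Gamma;\mathbb R)$ is the pullback of the class of a cocycle on $Q$ with sup norm at most $4200$.*

The difficulty is that $w$ is arbitrary. Its axis may overlap its translates along most of a period, so small cancellation theory does not apply to $w$. We apply it instead to a suitable free subgroup containing $w$.

Section 2 contains two results on free groups, and Section 3 uses them to find this subgroup. In Section 4 we construct normal forms for the resulting quotient. Section 5 proves Theorem 1.3, and Section 6 gives the applications to Dehn surgery. A lemma on subgroups of bounded rank is proved in Section 7.

## 2. Short consequences of a relator

In this section $J$ is a finitely generated free group acting freely and cocompactly on a metric simplicial tree $T$. Write $|g|$ for translation length in $T$. For a nontrivial finitely generated subgroup $H\le J$, let $T_H$ be its minimal subtree, and let $v(H)=v_T(H)$ be the total length of the graph $T_H/H$.

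**Lemma 2.1.** *Suppose $J=\langle H,g\rangle$ and $T_H\cap gT_H$ contains a segment of length $d>0$. Then $v(J)\le v(H)$. If moreover $\operatorname{rank}J>\operatorname{rank}H$, then $v(J)\le v(H)-d$.*

**Proof.** The union of the $J$-translates of $T_H$ is connected, so it equals $T_J$. Hence $T_H/H\to T_J/J$ is onto, which gives the first assertion.

If the rank increases, then $J=H*\langle g\rangle$, because free groups of finite rank are Hopfian. We may assume that the segment is a union of edges. Form an auxiliary graph whose vertices are the edges of $T_H/H$, with one arc from $[g^{-1}e]$ to $[e]$ for each edge $e$ of the segment.

A circuit in this graph would give a product $h_ng^{\pm1}\cdots h_1g^{\pm1}$, with $h_i\in H$, that preserves an edge of $T$. The product is reduced in $H*\langle g\rangle$, since a cancellation would mean that the circuit retraces an arc. This contradicts the freeness of the action, so the auxiliary graph is a forest.

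A component with $n$ arcs therefore consists of $n+1$ edges of $T_H/H$ with a common image in $T_J/J$. Summing over components gives $v(H)-v(J)\ge d$. $\square$

We use three classical theorems.

- A one-relator group whose relator is not a proper power is locally indicable, and in particular torsion-free [Br].
- The integral group ring of a locally indicable group has no zero divisors [H].
- No nonempty proper subword of a cyclically reduced relator is trivial in the one-relator group [We].

The next result is in the spirit of Louder and Wilton's work [LW], in which a one-relator group is governed by subgroups of small rank containing the relator.

**Proposition 2.2.** *Suppose $w\in J$ is nontrivial and not a proper power, and that its geodesic loop crosses every edge of $G=T_J/J$. Let $c\ne1$ lie in the normal closure of $w$ in $J$.*

*(i) We have $|c|\ge v(J)$.*

*(ii) If $|c|\le\mu\,v(J)$ for an integer $\mu$, then $w$ lies in a subgroup $H\le J$ with $\operatorname{rank}H\le\mu$ and $v(H)\le|c|$.*

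**Proof.** Let $P=J/\langle\!\langle w\rangle\!\rangle$, and let $\widetilde G\to G$ be the cover with deck group $P$. The loop $w$ lifts to an embedded circle $\lambda\subset\widetilde G$. This follows from [We], applied to the rose obtained by identifying all vertices of $G$. The module of 1-cycles of $\widetilde G$ is $\mathbb ZP\cdot\lambda$.

A lift of the geodesic loop of $c$ contains an embedded circle $s$ as a subpath. Write $s=\alpha\lambda$ with $0\ne\alpha\in\mathbb ZP$. For an edge $e$ of $\widetilde G$, write the parts of $\lambda$ and $s$ in the orbit $Pe$ as $\lambda_e\,e$ and $s_e\,e$, where $\lambda_e,s_e\in\mathbb ZP$. Then $\lambda_e\ne0$, so $s_e=\alpha\lambda_e\ne0$. Thus $s$ projects onto $G$, proving (i).

Under the hypothesis of (ii), some orbit $Pe$ contains at most $\mu$ edges of $s$. After translating, we may assume that $e$ lies on both $\lambda$ and $s$. Set
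$$P_1=\langle\operatorname{supp}\alpha,\ \operatorname{supp}\lambda_e\rangle,\qquad X=P_1\lambda\subset\widetilde G .$$

We check that $X$ is connected. Consider the union of the circles $a\lambda$ with $a\in\operatorname{supp}\alpha$. Each of its components contributes a nonzero cycle to $s$, so there is only one component. It contains $e$, and hence meets $\lambda$. For $b\in\operatorname{supp}\lambda_e$, the circles $b\lambda$ and $\lambda$ share the edge $be$. Thus all the generators of $P_1$ preserve the component of $X$ containing $\lambda$, and $X$ is connected.

The finite graph $X/P_1$ immerses in $G$. Let $H\le J$ be its fundamental group, conjugated so as to contain $w$. The part of $\lambda$ in any $P_1$-orbit of edges of $X$ is nonzero. Multiplying by $\alpha\in\mathbb ZP_1$ shows that the same holds for $s$. So $s$ maps onto $X/P_1$, and $v(H)\le|c|$.

It remains to bound the rank. Let $\beta\lambda$ be a cycle in $X$, with $\beta\in\mathbb ZP$. The edges of $X$ in $Pe$ form the single orbit $P_1e$, so $\beta\lambda_e\in\mathbb ZP_1$. Splitting $\beta$ according to left cosets of $P_1$ and using the absence of zero divisors, we get $\beta\in\mathbb ZP_1$. The first map in the exact sequence
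$$H_1(X)\to H_1(X/P_1)\to H_1(P_1)\to0$$
therefore has cyclic image, and $\operatorname{rank}H\le b_1(P_1)+1$.

Suppose a homomorphism $\phi\colon P_1\to\mathbb Z$ vanishes on $\operatorname{supp}s_e$, and grade the domain $\mathbb ZP_1$ by $\phi$. The product $\alpha\lambda_e$ is homogeneous of degree zero, so both factors are homogeneous. Since $1\in\operatorname{supp}\lambda_e$, both have degree zero, whence $\phi=0$. The set $\operatorname{supp}s_e$ has at most $\mu$ elements, and one of them is $1$. Thus $b_1(P_1)\le\mu-1$. $\square$

## 3. A small cancellation subgroup containing a given element

Return to $Y=\mathbb H^3/\Gamma$, and fix $o\in\mathbb H^3$.

**Definition 3.1.** Let $0<\eta\le\frac12$. An *$(\eta,A)$-model* of a nontrivial subgroup $H\le\Gamma$ is a metric simplicial tree $T$ with a free, minimal, cocompact $H$-action, together with an equivariant 1-Lipschitz map $f\colon T\to\mathbb H^3$ satisfying
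$$d(fx,fy)\ge(1-\eta)\,d(x,y)-A .$$

A subgroup with a model is free and convex cocompact. A model restricts to a model of each nontrivial finitely generated subgroup. We have $(1-\eta)|g|\le\ell(g)\le|g|$, and so $v_T(H)\ge\operatorname{sys}(Y)$.

For two metric graphs marked by the same free group, the optimal Lipschitz constant of a map respecting the markings is the supremum of the ratios of translation lengths [FM]. An equivariant map to a minimal tree is onto. So any two $(\eta,A)$-models $T,T'$ of $H$ satisfy
$$v_{T'}(H)\le(1-\eta)^{-1}v_T(H).\tag{3.1}$$

The following lemma is a quantitative form of a known principle; see [KW, Wh]. We prove it in Section 7.

**Lemma 3.2.** *Given $\rho$ and $\eta$, there are $A$ and $R_0$ such that the following holds when $\operatorname{sys}(Y)\ge R_0$. Every nontrivial subgroup $H\le\Gamma$ generated by at most $\rho$ elements has an $(\eta,A)$-model, and*
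$$\sum_{h\in H}e^{-d(o,ho)}<\infty .$$

For a closed convex set $\mathcal C\subset\mathbb H^3$, let $\pi_{\mathcal C}$ be the nearest point projection. It is 1-Lipschitz. Thinness of triangles gives the following standard fact.

> $(*)$ If $d(\pi_{\mathcal C}x,\pi_{\mathcal C}y)>2$, then the segment $[x,y]$ passes within distance $2$ of both $\pi_{\mathcal C}x$ and $\pi_{\mathcal C}y$.

Let $\mathcal C_H$ be the convex hull of the limit set of $H$, and put
$$O_H(g)=\operatorname{diam}\pi_{\mathcal C_H}(g\,\mathcal C_H)\in[0,\infty].$$

**Lemma 3.3.** *There is a constant $D=D(A)$ with the following property. Suppose $H$ is nontrivial and finitely generated, $T$ is an $(\eta,A)$-model of $\langle H,g\rangle$, and $O_H(g)>d+D$ with $d>0$. Then $T_H\cap gT_H$ contains a segment of length $d$.*

**Proof.** By $(*)$, there are two points of $\mathcal C_H$, more than $d+D$ apart, each within distance $2$ of $g\mathcal C_H$. By the Morse lemma, the Hausdorff distance between $f(T_H)$ and $\mathcal C_H$ is bounded in terms of $A$. So there are $D'=D'(A)$ and points $x,y\in T_H$ with $d(x,y)\ge d+D-D'$, each within $D'$ of $gT_H$. Removing a segment of length $D'$ from each end of $[x,y]$ leaves a segment in $gT_H$. Take $D=3D'+2$. $\square$

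We now find the desired subgroup by minimizing length, with a penalty for rank. Shortening a graph by folding a long overlap is a familiar device; compare [AO]. Proposition 2.2 deals with the case in which the rank reaches its permitted maximum.

**Proposition 3.4.** *For each positive integer $\Lambda$ there is $R_1$ such that the following holds when $\operatorname{sys}(Y)\ge R_1$. For every nontrivial $w\in\Gamma$ there are a convex cocompact free subgroup $H\le\Gamma$, a normal subgroup $W\lhd H$ containing $w$, and a number $\Delta\ge2$, such that:*

*(i) $O_H(g)\le\Delta$ for all $g\in\Gamma\setminus H$;*

*(ii) $\ell(\kappa)\ge\Lambda\Delta$ for all nontrivial $\kappa\in W$;*

*(iii) $H/W$ is torsion-free, and $\sum_{h\in H}e^{-d(o,ho)}<\infty$.*

**Proof.** Replacing $w$ by a root, assume that it is not a proper power in $\Gamma$. Put $\mu=6\Lambda$ and $\varepsilon=1/\mu$. Choose an integer $\rho$ and a number $\eta>0$ with
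$$(1+\varepsilon)^{\rho-\mu}>2\mu,\qquad(1-\eta)^{-2}\le1+\varepsilon/2 .$$
Take $A$ and $R_0$ from Lemma 3.2 for $\rho+1$ and $\eta$. Take $D$ from Lemma 3.3, and let $R_1=\max\{R_0,\mu(D+2)\}$.

A *candidate* is a subgroup $H\ni w$ of rank at most $\rho$, together with an $(\eta,A)$-model $T$. Its *cost* is
$$(1+\varepsilon)^{\operatorname{rank}H}\,v_T(H).$$
Let $F>0$ be the infimum of the costs. Choose a candidate $(H_0,T_0)$ of cost at most $F/(1-\eta)$.

Given $H_i$, suppose there is $g\notin H_i$ with $O_{H_i}(g)>D+1$ and $\operatorname{rank}\langle H_i,g\rangle\le\operatorname{rank}H_i$. Then set $H_{i+1}=\langle H_i,g\rangle$. If $T$ is a model of $H_n$, then Lemmas 2.1 and 3.3 and inequality (3.1) give
$$v_T(H_n)\le v_T(H_0)\le(1-\eta)^{-1}v_{T_0}(H_0).$$

This process stops. Indeed, $H_n$ is generated by elements that move a given point $x$ on the axis of $w$ in $T$ by at most $2v_T(H_n)$. By the Morse lemma, after translating $x$ by a power of $w$, the point $f(x)$ lies in a compact set independent of $n$. Since $\Gamma$ is discrete, there are only finitely many possibilities for $H_n$.

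We arrive at a candidate $(H,T)$ such that:

(a) its cost is at most $(1+\varepsilon/2)F$;

(b) if $g\notin H$ and $O_H(g)>D+1$, then $\operatorname{rank}\langle H,g\rangle=\operatorname{rank}H+1$.

Put $V=v_T(H)$, so that $\varepsilon V\ge D+2$. Let $W$ be the normal closure of $w$ in $H$. Then (iii) holds by [Br] and Lemma 3.2.

The loop $w$ crosses every edge of $T/H$. Otherwise its image would define a candidate of smaller rank and no greater length, whose cost would be less than $F$ by (a). So Proposition 2.2 applies to $w\in H$.

Suppose $g\notin H$ and $O_H(g)>d+D$ with $d\ge1$. Let $T'$ be a model of $J=\langle H,g\rangle$. By (b), Lemmas 2.1 and 3.3, and (3.1),
$$d\le v_{T'}(H)-v_{T'}(J)\le(1+\varepsilon/2)V-v_{T'}(J).\tag{3.2}$$

**Case 1:** $\operatorname{rank}H<\rho$.

Here $(J,T')$ is a candidate, so (a) gives
$$v_{T'}(J)\ge\frac{V}{(1+\varepsilon)(1+\varepsilon/2)}\ge(1-3\varepsilon/2)V.$$
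By (3.2), $d\le2\varepsilon V$. Hence (i) holds with $\Delta=3\varepsilon V$. By Proposition 2.2(i), each nontrivial $\kappa\in W$ has $\ell(\kappa)\ge V/2=\Lambda\Delta$.

**Case 2:** $\operatorname{rank}H=\rho$.

By (3.2), $d\le2V$, so (i) holds with $\Delta=3V$. Suppose some nontrivial $\kappa\in W$ had $|\kappa|\le\mu V$. Proposition 2.2(ii) would then give a candidate of cost at most
$$(1+\varepsilon)^{\mu}\mu V<\tfrac12(1+\varepsilon)^{\rho}V<F .$$
This is impossible, so $\ell(\kappa)\ge\mu V/2=\Lambda\Delta$. $\square$

## 4. Normal forms

Fix $H,W,\Delta$ as in Proposition 3.4, with $\Lambda=3300$, and put $\theta=33\Delta$. Call the cosets $c=gH$ *cells*, and set $W_c=gWg^{-1}$. A nontrivial element of $W_c$ moves every point of $\mathbb H^3$ by at least $100\theta$. Let $N\lhd\Gamma$ be the subgroup generated by all the $W_c$.

Let $\mathbf Y$ be the disjoint union of $\Gamma$ and the set of cells. Associate the convex set $\{go\}$ to $g\in\Gamma$, and the convex set $g\mathcal C_H$ to the cell $gH$. For $x,y\in\mathbf Y\setminus\{c\}$, put $d^\pi_c(x,y)=\operatorname{diam}(\pi_cx\cup\pi_cy)$. With $\theta_0=3\Delta$, the following *projection axioms* hold.

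- (P0) $d_c^\pi(x,x)\le\theta_0$.
- (P1) If $d^\pi_c(x,y)>\theta_0$, then $d^\pi_x(c,y)\le\theta_0$.
- (P2) Given $x$ and $y$, only finitely many $c$ have $d_c^\pi(x,y)>\theta_0$.

To see this, note first that all projections have diameter at most $\Delta$. Given $x$ and $y$, choose a point $q$ in the convex set of $y$, and let $p=\pi_xq$. If $d_c^\pi(x,y)>\theta_0$, then $(*)$ shows that the convex set of $c$ comes within distance $2$ of $[p,q]$. This segment projects to $p$ under $\pi_x$, so $d_x^\pi(c,y)\le2\Delta+2\le\theta_0$. Axiom (P2) follows because the family of translates of $\mathcal C_H$ is locally finite.

Bestvina, Bromberg, Fujiwara and Sisto [BBFS, Theorem 4.1 and Lemma 4.13] show that projections satisfying (P0)–(P2) can be replaced equivariantly by nonempty subsets $p_c(x)$ of the same spaces with the following properties, where $\theta=11\theta_0$ and $d_c(x,y)=\operatorname{diam}(p_cx\cup p_cy)$. Each $p_c(x)$ has diameter at most $\theta$. Given $x$ and $y$, only finitely many $c$ have $d_c(x,y)>\theta$. Finally,
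$$d_c(x,y)>\theta\ \Longrightarrow\ p_x(c)=p_x(y).\tag{4.1}$$

For a cell $c$, let $\mathcal P_c$ be the set of all subsets $p_c(x)$. The stabilizer of $c$ acts freely on $\mathcal P_c$, since these subsets are bounded.

**Lemma 4.1.** *One can designate certain ordered pairs in each $\mathcal P_c\times\mathcal P_c$ as* preferred*, so that:*

*(i) the set of preferred pairs is invariant under $\Gamma$ and under exchanging the entries, and it contains all pairs $(P,P)$;*

*(ii) for $P,P'\in\mathcal P_c$ there is exactly one $\kappa\in W_c$ with $(P,\kappa P')$ preferred, and this $\kappa$ minimizes $\operatorname{diam}(P\cup\kappa P')$.*

**Proof.** It suffices to treat $c=H$. The group $H\times\mathbb Z/2$ permutes the classes $WP\times WP'$. From each orbit choose one class, and in it a pair of least diameter, taking a pair $(P,P)$ when $WP=WP'$. Declare the orbit of this pair preferred.

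We must check that this orbit meets the chosen class in a single diagonal $W$-orbit. If $h\in H$ preserves the class, then $h\in W$. If $h$ exchanges $WP$ and $WP'$, then $h^2\in W$. Since $H/W$ is torsion-free, this gives $h\in W$ and $WP=WP'$, in which case the chosen pair is symmetric. $\square$

Let $x,y\in\mathbf Y$, and let $c\notin\{x,y\}$ be a cell. Call $c$ *large* for $(x,y)$ if $d_c(x,y)>2\theta$. Call it *bad* if $(p_cx,p_cy)$ is not preferred. The pair $(x,y)$ is *normal* if it has no bad cell. Normality is symmetric and $\Gamma$-invariant.

If $c$ is bad, the *correction* at $c$ replaces $y$ by $\kappa y$, where $\kappa\in W_c$ is given by Lemma 4.1(ii). We have
$$100\theta\le d_c(y,\kappa y)\le d_c(x,y)+d_c(x,\kappa y)\le2d_c(x,y).$$
So a bad cell has $d_c(x,y)\ge50\theta$, and in particular it is large. The correction is *mild* if $c$ is still large for $(x,\kappa y)$. This condition depends only on $c$ and the pair $(p_cx,p_cy)$, up to the action of $\Gamma$.

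The next lemma is a variant of the lemmas on standard paths in [BBFS].

**Lemma 4.2.**

*(i) Suppose $e$ is large for $(x,y)$. For every cell $b\notin\{x,y,e\}$ we have $p_be\in\{p_bx,p_by\}$. Hence the large cells of $(x,y)$ other than $e$ are the disjoint union of those of $(x,e)$ and those of $(e,y)$, with the same pairs of projections.*

*(ii) Two distinct large cells of $(x,y)$ can be labelled $a,b$ so that $p_ab=p_ay$ and $p_ba=p_bx$. We then write $a<b$.*

*(iii) Let $u\in\mathbf Y$. Call a large cell $b\ne u$ of $(x,y)$* exceptional for $u$ *if $p_bu\notin\{p_bx,p_by\}$. There are at most two such cells. If there are two, each satisfies $\min\{d_b(u,x),d_b(u,y)\}\le\theta$.*

**Proof.** (i) One of $d_e(b,x)$ and $d_e(b,y)$ exceeds $\theta$, so (4.1) gives the first assertion. Also by (4.1), $y$ is not large for $(x,e)$, and $x$ is not large for $(e,y)$. The second assertion follows.

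(ii) By (i), $p_ab$ equals $p_ay$ or $p_ax$. In the first case $d_a(x,b)>\theta$, so $p_ba=p_bx$. In the second case $p_ba=p_by$ for the same reason, and we exchange the labels.

(iii) Let $a<b$ be exceptional. Then $p_au\ne p_ab$, so (4.1) gives $d_b(x,u)=d_b(a,u)\le\theta$. Likewise $d_a(y,u)\le\theta$. Three exceptional cells could be labelled so that $a<b$ and $b<c$. This would give $d_b(x,y)\le2\theta$, a contradiction. $\square$

By (i), a mild correction removes one bad cell and leaves the others unchanged up to translation, along with their pairs of projections.

The free product decomposition below is of the kind obtained for rotating and spinning families in [DGO, CMM].

**Proposition 4.3.** *Fix $x\in\Gamma$, and let $\mathcal O$ be the set of cells $c$ with $(x,c)$ normal. Every $N$-orbit in $\mathbf Y$ contains exactly one $y$ with $(x,y)$ normal. Moreover, $N$ is the free product of the groups $W_c$ for $c\in\mathcal O$, and the stabilizer in $N$ of any cell $c$ is $W_c$.*

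**Proof.** Put $\Phi(x,y)=\sum_b\max\{d_b(x,y)-2\theta,0\}$. Suppose $(x,y)$ is not normal. Choose a bad cell $e$ for which $(x,e)$ has the fewest bad cells. By Lemma 4.2(i) it has none, so $e\in\mathcal O$. The same lemma gives
$$\Phi(x,y)=\Phi(x,e)+\Phi(e,y)+d_e(x,y)-2\theta .$$

Correct at $e$. If the correction is mild, then $\Phi$ does not increase and the number of bad cells drops. Otherwise, apply Lemma 4.2(iii) to $(x,\kappa y)$ with $u=e$. Using the triangle inequality at the exceptional cells, we get
$$\Phi(x,\kappa y)\le\Phi(x,e)+\Phi(e,\kappa y)+4\theta\le\Phi(x,y)-44\theta .$$
So finitely many corrections at cells of $\mathcal O$ lead to a normal pair. Applying this when $y$ is a cell shows that the groups $W_c$, $c\in\mathcal O$, generate $N$.

For $e\in\mathcal O$, let $U_e$ be the set of $y$ such that $e$ is bad for $(x,y)$. These sets miss $\mathcal O$. They are also pairwise disjoint: if $y\in U_e\cap U_f$ and $e<f$, then $p_ef=p_ey$, so $e$ is bad for $(x,f)$, a contradiction.

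By Lemma 4.1(ii), a nontrivial element of $W_e$ sends $\mathbf Y\setminus(U_e\cup\{e\})$ into $U_e$. Suppose $(x,y)$ is normal. It follows that a nonempty reduced word in the groups $W_e$, $e\in\mathcal O$, sends $y$ into some $U_e$, unless $y$ is a cell and the word is a single letter from $W_y$. Taking $y=x$ gives the free product decomposition. Taking $y$ arbitrary gives uniqueness and the assertion about stabilizers. $\square$

The uniform constant in Theorem 1.1 comes from the next result. It plays the role of the canonical representatives of Rips and Sela [RS].

**Proposition 4.4.** *Let $x,y,z\in\Gamma$, with $(x,y)$ and $(x,z)$ normal. Then at most three corrections turn $(y,z)$ into a normal pair.*

**Proof.** We begin with an observation. Suppose $(u,y)$ and $(u,z)$ are normal, and $b\ne u$ is bad for $(y,z)$. Then $b$ is exceptional for $u$. If in addition $d_b(u,y)\le\theta$, then the correction at $b$ is mild, because
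$$d_b(y,\kappa z)\ge d_b(u,\kappa z)-\theta\ge d_b(u,z)-\theta\ge d_b(y,z)-2\theta>2\theta .$$
By symmetry, the same holds if $d_b(u,z)\le\theta$.

Take $u=x$. By Lemma 4.2(iii), $(y,z)$ has at most two bad cells, and if it has two, then two mild corrections suffice. So we may assume that there is just one bad cell $e$, and that its correction $z'=\kappa z$ is not mild.

By Lemma 4.2(i), the pairs $(e,y)$ and $(e,z)$ are normal, and hence so is $(e,z')$. We claim that $p_ey\ne p_ez'$. Otherwise $p_ey$ and $p_ez$ lie in one $W_e$-orbit. Each forms a preferred pair with $p_ex$, so they are equal. This contradicts the fact that $e$ is bad.

Now take $u=e$. The pair $(y,z')$ has at most two bad cells, and $e$ is not one of them. Let $b$ be such a cell. If both $d_b(e,y)$ and $d_b(e,z')$ exceeded $\theta$, then (4.1) would give $p_ey=p_eb=p_ez'$. So the correction at $b$ is mild, and at most two further corrections suffice. $\square$

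## 5. The volume class

Choose $R\ge9$ large enough for Proposition 3.4 with $\Lambda=3300$, and for Lemma 3.2 with $\rho=1000$ and $\eta=\frac12$. Assume $\operatorname{sys}(Y)\ge R$. In proving Theorem 1.3 we may suppose $w\ne1$. We keep the notation of Section 4 and set $Q=\Gamma/N$.

We use homogeneous chains, writing $\|\cdot\|$ for the $\ell^1$-norm and a subscript for coinvariants. The volume class is represented by the cocycle $\omega$, where $\omega(g_0,\dots,g_3)$ is the signed volume of the straight simplex with vertices $g_io$.

The proof of the first lemma uses a positive supersolution of the Laplacian, an idea familiar from Sullivan's work [Su].

**Lemma 5.1.** *Suppose $L\le\Gamma$ satisfies $\sum_{g\in L}e^{-d(o,go)}<\infty$. Then $|\omega(u)|\le\pi\|\partial u\|$ for all $u\in\mathbb R[\Gamma^4]_L$.*

**Proof.** If $r$ is the distance from a point of $\mathbb H^3$, then
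$$\operatorname{div}\nabla(\operatorname{sech}r)=(2\tanh^2r-3)\operatorname{sech}r .$$
So the positive function $h(x)=\sum_{g\in L}\operatorname{sech}d(x,go)$ satisfies $\operatorname{div}\nabla h\le-h$ and $|\nabla h|\le h$. The vector field $Z=-\nabla h/h$ on $\mathbb H^3/L$ therefore has $|Z|\le1$ and $\operatorname{div}Z\ge1$.

Let $m$ be the signed multiplicity function of the straight chain $u$ in $\mathbb H^3/L$. It has compact support. Straight triangles have area at most $\pi$, so by Stokes' theorem the total variation of $m$ is at most $\pi\|\partial u\|$. The total variation of $|m|$ is no larger. Hence
$$|\omega(u)|\le\int|m|\le\int|m|\operatorname{div}Z\le\pi\|\partial u\|.\qquad\square$$

Apply this with $L=H$. By the Hahn–Banach theorem there is an $H$-invariant function $\xi$ on $H^3$ with $|\xi|\le\pi$ and $\delta\xi=\omega$ on $H^4$. Extend $\xi$ by $\Gamma$-invariance to all triples lying in a single cell, and by zero to the remaining triples. The cocycle $\omega'=\omega-\delta\xi$ represents the volume class and vanishes on quadruples lying in a single cell.

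Let $C_n=\mathbb Z[\Gamma^{n+1}]_N$, and let $B_*\subset C_*$ be the subcomplex spanned by tuples lying in a single cell. The group $Q$ acts on both. By Proposition 4.3,
$$B_*=\bigoplus_{c\in\mathcal O}B_*^c,\qquad B^c_n=\mathbb Z[c^{\,n+1}]_{W_c}.$$
The complexes $C_*$ and $B_*^c$ compute the homology of $N$ and of $W_c$. Since $N$ is the free product of the free groups $W_c$,
$$H_1(B)\xrightarrow{\ \cong\ }H_1(C),\qquad H_n(B)=H_n(C)=0\quad(n\ge2).\tag{5.1}$$

Suppose $a\in C_2$ and $\partial a\in B_1$. By (5.1), $H_2(C/B)=H_3(C/B)=0$. So there is $u\in C_3$ with $\partial u\equiv a$ modulo $B_2$, and
$$I(a)=\omega'(u)$$
does not depend on $u$. The function $I$ is additive and $Q$-invariant.

**Lemma 5.2.** *If $\partial a\in B_1$, $\|a\|\le40$ and $\|\partial a\|\le12$, then $|I(a)|\le4200$.*

**Proof.** Write $\partial a=\sum_cs_c$, where $s_c\in B_1^c$ is a cycle. At most $12$ terms are nonzero. We first fill each $s_c$ within $B^c_*$.

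Let $N\to W_c$ be the retraction that kills the other free factors. An $N$-orbit in $\Gamma$ meets $c$ in at most one $W_c$-orbit. So there is a map $r\colon\Gamma\to c$ that is equivariant under this retraction and restricts to the identity on $c$. It induces a chain retraction $r\colon C_*\to B^c_*$ of norm at most one.

For $c'\ne c$, the restriction of $r$ to $B_*^{c'}$ factors through $\mathbb Z[c^{\,*+1}]$. In that complex, coning fills any 1-cycle by a chain of no greater norm. Since
$$s_c=\partial r(a)-\sum_{c'\ne c}r(s_{c'}),$$
the cycle $s_c$ bounds a chain in $B^c_2$ of norm at most $52$. Hence there is $b\in B_2$ with $\partial b=\partial a$ and $\|b\|\le624$.

The integral cycle $z=a-b$ has norm at most $664$. Pair off the cancelling sides of its triangles to form a 2-complex with at most $996$ edges. The fundamental group of each component maps onto a subgroup $L\le N$ with at most $996$ generators, and that component lifts to a cycle in $\mathbb Z[\Gamma^3]_L$. The lifted cycle bounds because $L$ is free. By Lemma 3.2, we may apply Lemma 5.1 to $L$.

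Summing over components, we obtain $u\in C_3$ with $\partial u=z$ and $|\omega(u)|\le\pi\|z\|$. Therefore
$$|I(a)|=|\omega(u)-\xi(z)|\le2\pi\cdot664<4200.\qquad\square$$

**Proof of Theorem 1.3.** For $q_0,q_1\in Q$, let $\varphi_1(q_0,q_1)\in C_1$ be the class of a normal pair of lifts to $\Gamma$. By Proposition 4.3, this is well defined and $Q$-equivariant.

Given a triple $\sigma\in Q^3$, choose lifts $x,y,z$ with $(x,y)$ and $(x,z)$ normal. Suppose $z\mapsto\kappa z$ is a correction of $(y,z)$ at a cell $e$, and choose $t\in e$. In $C_1$ we have $(t,z)=(\kappa t,\kappa z)$, and so
$$\partial\big[(y,t,z)-(y,\kappa t,\kappa z)-(y,t,\kappa t)\big]=(y,\kappa z)-(y,z)-(t,\kappa t).$$
The last term lies in $B_1$.

Add one such chain to $(x,y,z)$ for each correction in Proposition 4.4. The result is a chain $\varphi_2(\sigma)\in C_2$ of norm at most $10$, such that $\partial\varphi_2\sigma-\varphi_1\partial\sigma$ lies in $B_1$ and has norm at most $3$. Make these choices on orbit representatives, so that $\varphi_2$ is $Q$-equivariant.

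For $\tau\in Q^4$ define
$$\Omega(\tau)=I(\varphi_2\partial\tau).$$
This is a $Q$-invariant cocycle, and $|\Omega|\le4200$ by Lemma 5.2.

It remains to identify its pullback. For a tuple $\sigma$ in $\Gamma$, let $\bar\sigma$ be its class in $C_*$, and let $p\sigma$ be its image in $Q$. If $\sigma$ is a pair, then $\bar\sigma-\varphi_1p\sigma$ is a 1-cycle. By (5.1) we may choose $k(\sigma)\in C_2$ equivariantly with
$$\partial k(\sigma)\equiv\bar\sigma-\varphi_1p\sigma\pmod{B_1}.$$
If $\sigma$ is a triple, the chain $\bar\sigma-\varphi_2p\sigma-k\partial\sigma$ then has boundary in $B_1$. Let $\gamma(\sigma)$ be the value of $I$ on this chain. Then $\gamma$ is a $\Gamma$-invariant 2-cochain, and for $\tau\in\Gamma^4$,
$$\delta\gamma(\tau)=I(\partial\bar\tau-\varphi_2\partial p\tau)=\omega'(\tau)-\Omega(p\tau).$$
So $\Omega$ pulls back to the volume class. $\square$

**Remark 5.3.** Boundedness of cohomology classes of relatively hyperbolic pairs is known in general [F], with constants depending on the pair. What matters here is that the bound depends on neither $Y$ nor $w$.

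## 6. Dehn surgeries on knots

**Proof of Theorem 1.1.** Let $M$ be the exterior of the knot, and let $w\in\Gamma$ represent the knot. Collapsing the filling solid torus to a point gives maps
$$Y\longrightarrow M/\partial M\longleftarrow\Sigma .$$
Up to sign, both fundamental classes map to the class of $(M,\partial M)$.

We have $\pi_1(M/\partial M)=\Gamma/\langle\!\langle w\rangle\!\rangle$. So the quotient of Theorem 1.3 determines a map $M/\partial M\to K(Q,1)$. Let $j\colon Y\to K(Q,1)$ and $j'\colon\Sigma\to K(Q,1)$ be the composites. Then
$$\operatorname{vol}(Y)=|\langle\Omega,j_*[Y]\rangle|=|\langle\Omega,j'_*[\Sigma]\rangle|\le4200\,\|\Sigma\|.\qquad\square$$

**Proof of Corollary 1.2.** We may assume that $s=\operatorname{sys}(Y)\ge R$. The manifold $\Sigma$ is a surgery on the dual knot in $Y$, so Theorem 1.1 applies. Since $Y$ contains an embedded open ball of radius $s/2$,
$$e^s\le\pi(\sinh s-s)\le\operatorname{vol}(Y)\le4200\,\|\Sigma\|.$$
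The corollary follows because $\log4200<9\le R$. $\square$

The logarithmic order of growth cannot be improved, as the case $Y=\Sigma$ already shows. Congruence covers of a closed arithmetic manifold have systole at least $\frac23\log\|\Sigma\|-O(1)$ by [KSV].

**Corollary 6.1.** *If a knot exterior has a Seifert fibered Dehn filling, then all of its hyperbolic Dehn fillings have systole less than $R$.*

In particular, the method of [BC], which passes from a Seifert fibered filling to the other fillings of the same exterior, reaches only hyperbolic manifolds of bounded systole, whichever knots are used.

We have not estimated $R$, and we have not tried to optimize the constant $4200$. Two problems remain open here. The first is whether the constant can be taken to approach the volume of the regular ideal tetrahedron as $\operatorname{sys}(Y)\to\infty$. The second is whether Theorem 1.1 holds for links of $k$ components, with $R$ depending on $k$.

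## 7. Proof of Lemma 3.2

We use carrier graphs of nearly minimal length, following [Wh], with a penalty for each edge. Set $d_j=1$ for $j>3\rho$. For $j=3\rho,\dots,1$, define in turn
$$t_j=d_{j+1}+3,\qquad b_j=\max\{(2t_j+4)/\eta,\ 4\log(6\rho)\},\qquad d_j=6\rho\,b_j+1 .$$
Put $A=2t_1+4$ and $R_0=d_1$.

A *carrier* is a finite connected graph $G$ with first Betti number at most $\rho$, together with a $\pi_1$-surjective map to $\mathbb H^3/H$ that is geodesic or constant on each edge. If $G$ has $n$ edges, its *weight* is its total length plus $d_1+\dots+d_n$. Choose a carrier whose weight exceeds the infimum by less than $1$.

Deleting an edge ending at a vertex of valence one would reduce the weight by at least $1$. So would merging and straightening two edges at a vertex of valence two. Thus either $G$ is a single loop or all its valences are at least three. In either case $n\le3\rho$. Write $t=t_n$ and $b=b_n$.

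*Every edge has length at least $b$.* A null-homotopic loop could be deleted, so every loop has length at least $R_0\ge b$. Contracting any other edge, of length $l$, adds at most $6\rho l$ to the total length and removes the penalty $d_n$. So $6\rho l>d_n-1$, which gives $l>b$.

*The angle $\vartheta$ between two half-edges at a vertex satisfies $\sin(\vartheta/2)\ge e^{-t}$.* Lift the half-edges to $\mathbb H^3$, and let $p,q$ be the points at distance $t$ along them. Suppose $d(p,q)\le1$. Subdivide the first at $p$, and reattach the second at $p$ in place of the vertex. This adds one edge and saves length at least $t-1$, so it reduces the weight by at least $2$. Hence $d(p,q)>1$, and the claim follows from
$$\sinh\big(d(p,q)/2\big)=\sinh t\,\sin(\vartheta/2).$$

Let $T$ be the universal cover of $G$, and let $f\colon T\to\mathbb H^3$ be the lifted map. The image of a segment in $T$ is a broken geodesic $x_0,x_1,\dots,x_m$ whose inner pieces have length at least $b$. By the law of cosines and the angle bound, the Gromov products at the corners satisfy
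$$(x_{i-1}\,|\,x_{i+1})_{x_i}\le t+1 .$$

We claim that $(x_0\,|\,x_{i+1})_{x_i}\le t+2$ for $1\le i<m$. This holds for $i=1$. If it holds for $i-1$, then
$$(x_0\,|\,x_{i-1})_{x_i}\ge b-t-2>t+2 .$$
The four point inequality, which holds in $\mathbb H^3$ with constant $1$, then gives the claim for $i$.

Each corner therefore costs at most $2t+4$ in length. A segment $[x,y]\subset T$ has at most $d(x,y)/b+1$ corners, so
$$d(fx,fy)\ge(1-\eta)\,d(x,y)-A .$$
In particular $\pi_1G\to H$ is injective, and $T$ is an $(\eta,A)$-model of $H$.

Finally, a ball of radius $r$ about a vertex of $T$ contains at most $(6\rho)^{r/b+1}\le6\rho\,e^{r/4}$ vertices. Since $d(fx,fy)\ge\frac12d(x,y)-A$, the series $\sum_{h\in H}e^{-d(o,ho)}$ converges. $\square$
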